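\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

\begin{document}
\title{\Large Convexity of drops below the Cheeger volume\\ in Gauss and Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study sets which minimize the perimeter plus a convex potential energy at fixed volume. In the Gauss space of any finite dimension, if $D^2g\ge\kappa I$, we prove uniqueness and convexity for all volumes larger than that of the centered ball of radius $2/\kappa$. This radius is optimal up to a factor two. In the Euclidean space the same proof leaves no restriction on the volume, and answers Almgren's question for the isotropic perimeter in every dimension. The main tool is a transport inequality built on the balls circumscribed to a convex body.
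\end{abstract}

\section{Introduction}

This paper is concerned with the shape of the solutions of
\begin{equation}\label{prob}
\min_{\mu(E)=v}\ \cF(E),\qquad \cF(E):=P_\mu(E)+\int_E g\,d\mu ,
\end{equation}
where $g$ is convex, $\mu$ is the standard Gaussian measure $\gamma$ or the Lebesgue measure, and $P_\mu$ is the corresponding perimeter. In the Gaussian setting, Chambolle, Goldman and Novaga obtained the following result, which holds in any Wiener space.

\begin{thm}[{\cite[Theorem 5.6]{CGN}}]\label{thCGN}
Let $g\in L^2_\gamma$ be convex and let $u$ minimize $\int|D_\gamma u|+\frac12\int(u-g)^2d\gamma$. Set $\bar\lambda=\inf\{\lambda:\gamma(u\le\lambda)>0\}$ and $\bar v=\gamma(u\le\bar\lambda)$. For $v>\bar v$, problem \eqref{prob} has exactly one solution, and it is convex.
\end{thm}

The number $\bar v$ plays the role of a Cheeger volume. Above it the constraint can be traded for a Lagrange multiplier, and the problem becomes a convex one. Below it this reduction is not available.

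The same barrier appears in the Euclidean space, where the convexity of the solutions of \eqref{prob} is a question attributed to Almgren. Convexity above the Cheeger volume goes back to Alter, Caselles and Chambolle \cite{ACC,CaCha}, and Figalli and Maggi \cite{FM} proved it for small volumes. The planar case was settled by McCann \cite{Mc98} and De Philippis and Goldman \cite{DPG}, see also Indrei \cite{I}. Indrei and Karakhanyan treated radial potentials \cite{IK1} and obtained a conditional result in $\R^3$ \cite{IK2}. Most recently, Bagagiolo, De Philippis and Goldman \cite{BDG} gave a new proof above the Cheeger volume, and they list the case of dimension at least three as open. For potentials with values in $\{0,+\infty\}$, the question was studied by Stredulinsky and Ziemer \cite{SZ}.

We prove two results which go below the Cheeger volume. Throughout, $n\ge2$ and $B_r$ is the centered ball of radius $r$ in $\R^n$.

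\begin{thm}\label{thG}
Let $\mu=\gamma$, let $\kappa>0$, and let $g:\R^n\to\R\cup\{+\infty\}$ be l.s.c.~with $g-\frac\kappa2|x|^2$ convex. If
\[\gamma(B_{2/\kappa})<v<\gamma(\{g<+\infty\}),\]
then \eqref{prob} has a unique solution, which is bounded and convex. The statement is false if $2/\kappa$ is replaced by any radius smaller than $1/\kappa$.
\end{thm}

The radius depends neither on the dimension nor on any other feature of $g$. For $g=\frac\kappa2|x|^2$ and $\kappa$ large, $\bar v$ is at least of order $\kappa^{-n/3}$, while our threshold has the optimal order $\kappa^{-n}$ (Remark \ref{remcomp}). For the Lebesgue measure, both the threshold and the uniform convexity disappear.

\begin{thm}\label{thE}
Let $\mu$ be the Lebesgue measure and let $g:\R^n\to\R\cup\{+\infty\}$ be l.s.c., convex and coercive. For every $0<v<|\{g<+\infty\}|$, problem \eqref{prob} has a solution. Every solution is bounded and convex, and any two solutions are translates of each other.
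\end{thm}

We do not decide whether Gaussian minimizers are convex for all volumes and all convex $g$. In particular we do not lower the threshold of Theorem \ref{thCGN} in infinite dimension. Unlike several of the works quoted above, we consider only the isotropic perimeter.

The idea is to minimize among convex sets first, and then to show that the convex body $K$ so obtained beats all other sets. For this we extend the normal of $K$ to a vector field $z$, using the balls which contain $K$. The field $z$ determines a convex function $\phi$ on $K$, and we compare $K$ with a set $E$ through a map $\nabla\psi\circ\nabla\phi:K\to E$ with $\psi$ convex.

Several ingredients have well-known ancestors. The lower bound on the perimeter follows Gromov's proof of the isoperimetric inequality, in the form of \cite{FMP}, and transport was applied to the planar problem in \cite{Mc98}. Compositions of gradient maps occur in \cite{ADM} and in the generalized geodesics of \cite{AGS}. Our estimate on a convex envelope is in the spirit of Alvarez, Lasry and Lions \cite{ALL}. The matrix inequality \eqref{cone} was suggested by the cone condition of Song and Weinkove for the $J$-equation \cite{SW}.

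Section \ref{secnot} collects notation and known facts. The field $z$ is constructed in Section \ref{secfield}, and the transport inequality is proved in Section \ref{sectr}. In Section \ref{secex} we show that \eqref{prob} has a convex solution. Sections \ref{secG} and \ref{secE} complete the proofs of Theorems \ref{thG} and \ref{thE}.

\section{Notation and preliminary results}\label{secnot}

We treat the two measures together. We write $d\mu=\rho\,dx$ with $\nabla\log\rho=-ax$, so that $a=1$ in the Gaussian case and $a=0$ in the Euclidean case. Set $d\sigma=\rho\,d\mathcal H^{n-1}$. Then $P_\mu(E)=\sigma(\partial^*E)$, and $P_\mu(E,O)=\sigma(\partial^*E\cap O)$ for $O$ open. Sets are identified up to null sets. Our assumptions are:
\begin{itemize}
\item[(H1)] $g:\R^n\to\R\cup\{+\infty\}$ is l.s.c., and $g-\frac\kappa2|x|^2$ is convex for some $\kappa\ge0$.
\item[(H2)] Either $a=1$, $\kappa>0$ and $r_*:=2/\kappa$; or $a=0$, $g$ is coercive and $r_*:=0$.
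\end{itemize}
In both cases $g-a|x|\to+\infty$ at infinity.

A \emph{convex body} is a compact convex set $K$ with nonempty interior, and $h_K$ is its support function. We call $K$ \emph{regular} if $\partial K$ is $C^\infty$ with positive principal curvatures. In that case $\nu$ is the outer normal, $A$ the second fundamental form, and $H=\tr A$. We put
\[\dive_\mu Y=\dive Y-a\,x\cdot Y,\qquad H_\mu=H-a\,x\cdot\nu .\]
For smooth $Y$, the tangential divergence theorem reads
\begin{equation}\label{tang}
\int_{\partial K}(\dive_{\partial K}Y-a\,x\cdot Y)\,d\sigma=\int_{\partial K}H_\mu\,Y\cdot\nu\,d\sigma .
\end{equation}

\begin{lem}\label{lemvar}
Let $K$ be regular, let $z,Y:K\to\R^n$ and $f:K\to\R$ be Lipschitz, and assume that $z=\nu$ on $\partial K$. If $p=\dive_\mu z-f$, then
\[
-\int_K(\nabla f+az)\cdot Y\,d\mu=\int_K\big[\tr(Dz\,DY)-p\dive_\mu Y\big]d\mu-\int_{\partial K}(f-H_\mu)\,Y\cdot\nu\,d\sigma .
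\]
\end{lem}

\begin{proof}
By approximation we may take $Y$ smooth. The field $X=(\dive_\mu Y)z-DY\,z-fY$ satisfies
\[\dive_\mu X=p\dive_\mu Y-\tr(Dz\,DY)-(\nabla f+az)\cdot Y,\]
and $X\cdot\nu=\dive_{\partial K}Y-a\,x\cdot Y-fY\cdot\nu$ on $\partial K$. Apply the divergence theorem and \eqref{tang}.
\end{proof}

\begin{lem}\label{lemcut}
If $\mu(E)$ and $\cF(E)$ are finite, then for a.e.~$r>0$,
\[\cF(E\cap B_r)\le\cF(E)-\int_{E\setminus B_r}(g-a|x|)\,d\mu .\]
\end{lem}

\begin{proof}
We have $\dive_\mu(x/|x|)\ge-a|x|$. Integrate this on $E\cap(B_{r'}\setminus B_r)$, and let $r'\to\infty$ along radii for which $\sigma(E\cap\partial B_{r'})\to0$. This gives $P_\mu(E\cap B_r)\le P_\mu(E)+a\int_{E\setminus B_r}|x|\,d\mu$.
\end{proof}

We shall use the following two known results. Hessians of convex functions are understood in the sense of Alexandrov. They coincide a.e.~with the density of the distributional Hessian, whose singular part is nonnegative.

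\begin{thm}[\cite{CNS}, see also \cite{DPF}]\label{thCNS}
If $K$ is a regular convex body and $w\in C^\infty(K)$, then the convex envelope of $w$ on $K$ is of class $C^{1,1}$ up to the boundary.
\end{thm}

\begin{thm}[\cite{Mc95,Mc97}]\label{thMc}
Let $\tau_0,\tau_1$ be nonnegative integrable densities on $\R^n$ with the same positive mass. There is a convex function $\psi$ such that $\nabla\psi$ pushes $\tau_0$ forward to $\tau_1$. For $\tau_0$-a.e.~$\xi$, writing $y=\nabla\psi(\xi)$, the matrix $D^2\psi(\xi)$ is invertible and
\[\tau_0(\xi)=\tau_1(y)\det D^2\psi(\xi),\qquad\nabla\psi^*(y)=\xi,\qquad D^2\psi^*(y)=D^2\psi(\xi)^{-1},\]
where $\psi^*$ is the convex conjugate of $\psi$.
\end{thm}

Finally, we set $F(\xi)=\sqrt{1+|\xi|^2}$ and, for a positive definite matrix $M$,
\[\Theta(M)=\tr M-n-\log\det M .\]
This quantity is nonnegative and vanishes only at $M=I$. Moreover $\Theta(M)+\Theta(M^{-1})=\tr(M+M^{-1}-2I)$.

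\section{Extension of the normal to a convex body}\label{secfield}

In this section and the next, $K$ is a regular convex body and $f:\R^n\to\R$ is a function such that
\begin{equation}\label{sub}
f+\tfrac\kappa2|x|^2\text{ is concave},\qquad H_\mu\le f\text{ on }\partial K,\qquad\mu(K)\ge\mu(B_{r_*}).
\end{equation}
Let $q$ be the convex envelope of $-|x|^2/2$ on $K$. By Theorem \ref{thCNS}, $q\in C^{1,1}(K)$. Every $x\in\inte K$ admits a finite decomposition
\begin{equation}\label{dec}
x=\sum_i\theta_ix_i,\qquad q(x)=-\frac12\sum_i\theta_i|x_i|^2,\qquad x_i\in\partial K,\quad\theta_i>0,\quad\sum_i\theta_i=1 .
\end{equation}
The function $u=q+|x|^2/2$ is convex and vanishes on $\partial K$. In the interior,
\[-2u(x)=\sum_i\theta_i|x_i|^2-|x|^2=\sum_i\theta_i|x_i-x|^2>0 .\]
In particular, on $\partial K$ the gradient $\nabla u$ is a positive multiple of $\nu$. We define
\[t=\sqrt{-2u},\qquad R=\sqrt{|\nabla u|^2+t^2},\qquad z=\frac{\nabla u}R,\qquad\phi=-t .\]
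The field $z$ is Lipschitz on $K$ and equals $\nu$ on $\partial K$. Moreover $\nabla\phi=\nabla u/t$, so that
\[z=\nabla F(\nabla\phi),\qquad R=tF(\nabla\phi),\qquad \Phi:=D^2\phi=\frac{D^2u}t+\frac{\nabla u\otimes\nabla u}{t^3}\ge\frac It .\]
Thus $\phi$ is uniformly convex, locally $C^{1,1}$ in $\inte K$, and $|\nabla\phi|\to\infty$ at $\partial K$. It follows that $\nabla\phi$ is a locally bi-Lipschitz homeomorphism from $\inte K$ onto $\R^n$. The matrix $Dz=D^2F(\nabla\phi)\Phi$ is similar to the symmetric matrix
\[Z=\Phi^{1/2}D^2F(\nabla\phi)\,\Phi^{1/2}.\]

\begin{prop}\label{propz}
Assume \eqref{sub} and set $p=\dive_\mu z-f$. For every $x\in\inte K$, the body $K$ lies in a closed ball of radius $R(x)$. Moreover, a.e.~in $K$,
\begin{equation}\label{cone}
Z\ge\frac1R\,I,\qquad p\le\frac1R,\qquad\frac aR\le\frac\kappa2 .
\end{equation}
\end{prop}

\begin{proof}
\step1 Fix $x\in\inte K$ and a decomposition \eqref{dec}. Write $R,z,t$ for their values at $x$, and let $c=-\nabla q(x)=x-Rz$. The convex function
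\[\tilde q(y)=q(y)-q(x)-\nabla q(x)\cdot(y-x)\]
is nonnegative, and $\sum\theta_i\tilde q(x_i)=0$. Hence it vanishes on the convex hull of the $x_i$. Since $q=-|y|^2/2$ on $\partial K$,
\begin{equation}\label{qtilde}
\tilde q(y)=\tfrac12\big(R^2-|y-c|^2\big)\qquad\text{for }y\in\partial K .
\end{equation}
Therefore $K$ lies in the closed ball of center $c$ and radius $R$, and touches its boundary at each $x_i$. The normals at these points are
\begin{equation}\label{nui}
\nu_i=\frac{x_i-c}R=z+\frac{x_i-x}R .
\end{equation}
Among balls of a given radius, the centered one has the largest measure. So \eqref{sub} gives $R\ge r_*$, which is the third inequality in \eqref{cone}.

\step2 Assume from now on that $\nabla q$ is differentiable at $x$, and let $B=D^2q(x)\ge0$. Differentiating $R^2=|\nabla u|^2-2u$ we find $\nabla R=Bz$, and thus
\begin{equation}\label{Dz}
Dz=\frac1R\big(I+(I-z\otimes z)B\big).
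\end{equation}
Since $|z|<1$, the eigenvalues of $(I-z\otimes z)B$ are nonnegative. This proves that $Z\ge I/R$.

\step3 We claim that
\begin{equation}\label{key}
\tr\big((I-z\otimes z)B\big)\le\sum_i\theta_i\big(R\,H(x_i)-(n-1)\big).
\end{equation}
Let $W$ be the span of the vectors $x_i-x$, and let $\Pi$ be the orthogonal projection onto $W^\perp$. As $\tilde q$ vanishes on the segments $[x,x_i]$, we have $B=\Pi B\Pi$. By \eqref{nui}, $\Pi\nu_i=\Pi z$ for all $i$. Hence, with $P_i=I-\nu_i\otimes\nu_i$, the operator
\[G:=\Pi(I-z\otimes z)\Pi=\Pi P_i\Pi\]
does not depend on $i$. It is positive definite on $W^\perp$. Let $(e_k)$ be an orthonormal basis of $W^\perp$ with $Ge_k=\beta_ke_k$, and put $\xi_{ik}=\beta_k^{-1/2}P_ie_k$. For each $i$, the vectors $(\xi_{ik})_k$ are orthonormal and tangent to $\partial K$ at $x_i$. They satisfy $\Pi\xi_{ik}=\beta_k^{1/2}e_k$.

Fix $k$, and let $x_i(s)$ be the geodesic of $\partial K$ leaving $x_i$ with velocity $\xi_{ik}$. By \eqref{qtilde},
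\[\tilde q(x_i(s))=\frac{s^2}2\big(R\,A_{x_i}(\xi_{ik},\xi_{ik})-1\big)+o(s^2).\]
On the other hand, since $B=\Pi B\Pi$,
\[\tilde q\Big(\sum_i\theta_ix_i(s)\Big)=\frac{s^2}2\,\beta_k\,Be_k\cdot e_k+o(s^2).\]
The convexity of $\tilde q$ then gives
\[\beta_k\,Be_k\cdot e_k\le\sum_i\theta_i\big(R\,A_{x_i}(\xi_{ik},\xi_{ik})-1\big).\]
We sum over $k$. The left-hand side becomes $\tr(GB)=\tr((I-z\otimes z)B)$. By Step 1, the form $RA_{x_i}-I$ is nonnegative on the tangent space at $x_i$, so its sum over an orthonormal family is at most its trace. This proves \eqref{key}, also when $W^\perp=\{0\}$.

\step4 From \eqref{Dz}, \eqref{key} and \eqref{sub},
\[\dive z-\frac1R\le\sum_i\theta_iH(x_i)\le\sum_i\theta_i\big(f(x_i)+a\,x_i\cdot\nu_i\big).\]
Recall that $t^2=\sum\theta_i|x_i-x|^2$. The concavity assumption and \eqref{nui} give
\[\sum_i\theta_if(x_i)\le f(x)-\frac\kappa2t^2,\qquad\sum_i\theta_i\,x_i\cdot\nu_i=x\cdot z+\frac{t^2}R .\]
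We conclude that $p\le\frac1R+t^2\big(\frac aR-\frac\kappa2\big)\le\frac1R$.
\end{proof}

\section{The transport inequality}\label{sectr}

We keep the notation of Section \ref{secfield} and set
\[J(E)=P_\mu(E)-\int_Ef\,d\mu,\qquad e(K,f)=\int_{\partial K}(f-H_\mu)\,d\sigma .\]
By the divergence theorem,
\begin{equation}\label{intp}
P_\mu(K)=\int_K\dive_\mu z\,d\mu,\qquad J(K)=\int_Kp\,d\mu .
\end{equation}

Let $E$ be a bounded set of finite perimeter with $m:=\mu(E)/\mu(K)>0$. Denote by $U$ the interior of the convex hull of the support of $\chi_E\,dx$. The push-forward $\tau$ of $\chi_K\mu$ by $\nabla\phi$ has an a.e.~positive density on $\R^n$. Let $\psi$ be the convex function given by Theorem \ref{thMc} which sends $\tau$ to $\frac1m\chi_E\mu$, normalized by $\psi(0)=0$. Since $\nabla\psi\in E$ a.e., $\psi$ is finite and Lipschitz on $\R^n$, and $\psi\le h_U$. The conjugate $\psi^*$ is finite on $U$. For a.e.~$x\in K$ we define
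\[S=\nabla\psi(\nabla\phi),\qquad Y=S-x,\qquad M=\Phi^{1/2}D^2\psi(\nabla\phi)\,\Phi^{1/2}>0 .\]
The map $S$ pushes $\chi_K\mu$ forward to $\frac1m\chi_E\mu$. The Jacobian equation reads $\rho(S)\det M=m\rho(x)$, that is,
\begin{equation}\label{jac}
\log\det M=\log m+a\,x\cdot Y+\frac a2|Y|^2 .
\end{equation}
To identify the equality cases we also need the quantity
\[\cR=\sup\Big\{\Big(1-\frac\Lambda{\sqrt{1+\Lambda^2}}\Big)P_\mu(E,O)\ :\ O\subset U\text{ open},\ \psi^*\text{ is $\Lambda$-Lipschitz on }O\Big\}.\]

\begin{prop}\label{proptr}
Assume \eqref{sub}, and let $\ell>\sup_E|y|$ and $\ell'=\max_K|x|$. Then
\[
\frac{J(E)}m-(1-\log m)J(K)+(\ell+\ell')\,e(K,f)\ \ge\ \frac\cR m+\int_K\Big(\frac{\Theta(M^{-1})}R+\frac\kappa4|Y|^2\Big)d\mu .
\]
\end{prop}

\begin{proof}
\step1 We first estimate the perimeter. Let $w_k$ be the mollification, at scale $1/k$, of the largest $k$-Lipschitz function below $\psi^*$. These functions are smooth and convex on $\R^n$. On each compact subset of $U$ they eventually coincide with the mollifications of $\psi^*$. Hence $\nabla w_k\to\nabla\psi^*$ and $D^2w_k\to D^2\psi^*$ a.e.~in $U$, and thus a.e.~in $E$.

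The fields $\zeta_k=\nabla F(\nabla w_k)$ satisfy $|\zeta_k|\le1$ and $\dive\zeta_k\ge0$, and
\[\int_E\dive_\mu\zeta_k\,d\mu\le\int_{\partial^*E}|\zeta_k|\,d\sigma .\]
If $O$ and $\Lambda$ are as in the definition of $\cR$, then $\limsup|\zeta_k|\le\Lambda/\sqrt{1+\Lambda^2}$ at every point of $O$. By Fatou's lemma,
\[P_\mu(E)-\cR\ge\int_E\Big[\tr\big(D^2F(\nabla\psi^*)D^2\psi^*\big)-a\,y\cdot\nabla F(\nabla\psi^*)\Big]d\mu(y).\]
At $y=S(x)$ we have $\nabla\psi^*(y)=\nabla\phi(x)$ and $D^2\psi^*(y)=D^2\psi(\nabla\phi(x))^{-1}$. So the integrand equals $\tr(ZM^{-1})-a\,S\cdot z$. Changing variables and using \eqref{intp}, we get
\begin{equation}\label{s1}
\frac{P_\mu(E)-\cR}m-P_\mu(K)\ge\int_K\big[\tr\big(Z(M^{-1}-I)\big)-a\,z\cdot Y\big]d\mu .
\end{equation}

\step2 For the potential, the concavity of $f+\frac\kappa2|x|^2$ gives
\begin{equation}\label{s2}
\int_Kf\,d\mu-\frac1m\int_Ef\,d\mu=\int_K\big(f(x)-f(S)\big)d\mu\ge\int_K\Big[-\nabla f\cdot Y+\frac\kappa2|Y|^2\Big]d\mu .
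\end{equation}

\step3 We now show that
\begin{equation}\label{s3}
-\int_K(\nabla f+az)\cdot Y\,d\mu\ge\int_K\big[\tr\big((Z-pI)(M-I)\big)+a\,p\,x\cdot Y\big]d\mu-(\ell+\ell')\,e(K,f).
\end{equation}
Let $\psi_k$ be the mollification of $\psi$ at scale $1/k$, and let $\eta_k$ be a regularized maximum of $\psi_k$ and $\ell|\xi|-k$. By this we mean their composition with a smooth convex function of two variables, whose partial derivatives are nonnegative with sum one, and which equals the maximum when the variables differ by at least one.

The Lipschitz constant of $\psi$ is smaller than $\ell$. So, for large $k$, the function $\eta_k$ is smooth and convex, $|\nabla\eta_k|\le\ell$, and $\eta_k=\ell|\xi|-k$ outside a compact set. On any fixed ball, $\eta_k=\psi_k$ eventually.

The field $Y_k=\nabla\eta_k(\nabla\phi)-x$ is locally Lipschitz in $\inte K$ and equals $\ell\nabla u/|\nabla u|-x$ near $\partial K$. It is therefore Lipschitz on $K$, and $|Y_k|\le\ell+\ell'$. With $M_k=\Phi^{1/2}D^2\eta_k(\nabla\phi)\Phi^{1/2}\ge0$ we have
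\[\tr(Dz\,DY_k)=\tr\big(Z(M_k-I)\big),\qquad\dive Y_k=\tr(M_k-I).\]
Since $f-H_\mu\ge0$ on $\partial K$, Lemma \ref{lemvar} gives \eqref{s3} with $Y_k,M_k$ in place of $Y,M$.

The homeomorphism $\nabla\phi$ and its inverse preserve null sets, so $Y_k\to Y$ and $M_k\to M$ a.e. By \eqref{cone}, $\tr((Z-pI)M_k)\ge0$, and all the other terms are uniformly bounded. Thus \eqref{s3} follows from Fatou's lemma and dominated convergence.

\step4 We add \eqref{s1} and \eqref{s2}, use \eqref{s3}, and eliminate $a\,x\cdot Y$ by \eqref{jac}. This shows that $\frac1m(J(E)-\cR)-J(K)+(\ell+\ell')e(K,f)$ is at least
\[\int_K\Big[\tr\big(Z(M+M^{-1}-2I)\big)-p\,\Theta(M)+\frac{\kappa-ap}2|Y|^2-p\log m\Big]d\mu .\]
As $M+M^{-1}-2I\ge0$, the inequalities \eqref{cone} yield
\[\tr\big(Z(M+M^{-1}-2I)\big)-p\,\Theta(M)\ge\frac{\Theta(M)+\Theta(M^{-1})}R-\frac{\Theta(M)}R=\frac{\Theta(M^{-1})}R,\]
as well as $\kappa-ap\ge\kappa/2$. We conclude by \eqref{intp}.
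\end{proof}

\section{Existence of a convex minimizer}\label{secex}

We want to apply Proposition \ref{proptr} to a minimizer among convex sets. The following lemma spares us any regularity theory for such a set.

\begin{lem}\label{lemreg}
Let $f:\R^n\to\R$ be concave, and let $K$ be a convex body such that, for some $\Lambda\ge0$,
\begin{equation}\label{almost}
J(K')\ge J(K)-\Lambda\big(\mu(K')-\mu(K)\big)^2\qquad\text{for all convex bodies }K'.
\end{equation}
Then there are regular convex bodies $K_\eps\to K$ in the Hausdorff distance, and numbers $\delta_\eps\to0$, such that $H_\mu\le f+\delta_\eps$ on $\partial K_\eps$ and $e(K_\eps,f+\delta_\eps)\to0$.
\end{lem}

\begin{proof}
\step1 Let $h=h_K$. At a.e.~$\theta\in S^{n-1}$, $h$ has a second order expansion. Let $Q(\theta)\ge0$ be the restriction of $D^2h(\theta)$ to $\theta^\perp$. We claim that at such a point
\begin{equation}\label{aesub}
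Q(\theta)>0,\qquad\tr Q(\theta)^{-1}\le f(\nabla h(\theta))+a\,h(\theta).
\end{equation}
Let $x_0=\nabla h(\theta)\in\partial K$, and write points as $y=x_0+y'+y_n\theta$ with $y'\perp\theta$. Fix $\eta>0$ and put $Q'=Q(\theta)+\eta I$. There is $\delta>0$ such that, for $y\in K$ and $\xi\in\theta^\perp$ with $0<|\xi|\le\delta$,
\[y_n+\xi\cdot y'\le h(\theta+\xi)-x_0\cdot(\theta+\xi)<\tfrac12Q'\xi\cdot\xi .\]
Hence the convex function
\[w(y)=y_n+\max_{\xi\in\theta^\perp,\,|\xi|\le\delta}\big(\xi\cdot y'-\tfrac12Q'\xi\cdot\xi\big)\]
vanishes at $x_0$ and is negative on $K\setminus\{x_0\}$. Near $x_0$ it equals $y_n+\frac12Q'^{-1}y'\cdot y'$. So $X=\nabla w/|\nabla w|$ is smooth there, with $\dive_\mu X(x_0)=\tr Q'^{-1}-a\,h(\theta)$.

For small $s>0$, the set $K_s=K\cap\{w\le-s\}$ is a convex body. The set $K\setminus K_s$ has positive measure and shrinks to $x_0$ as $s\to0$. The divergence theorem on $K\setminus K_s$ gives, for a.e.~small $s$,
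\[J(K_s)-J(K)\le\int_{K\setminus K_s}(f-\dive_\mu X)\,d\mu .\]
We divide by $\mu(K\setminus K_s)$, use \eqref{almost} and let $s\to0$, to obtain $\dive_\mu X(x_0)\le f(x_0)$. Letting $\eta\to0$ proves \eqref{aesub}.

\step2 We smooth $K$ by averaging over rotations, a classical device (see \cite{Sch}). Let $\pi_\eps$ be a probability measure on $SO(n)$ with smooth density, supported within distance $\eps$ of the identity. Then
\[h_\eps(\theta)=\int h(T\theta)\,d\pi_\eps(T)\]
is smooth away from the origin. It is the support function of a convex body $K_\eps$, and $K_\eps\to K$.

Fix $\theta\in S^{n-1}$. For $\pi_\eps$-a.e.~$T$, Step 1 applies at $T\theta$. By dominated convergence, and by Fatou's lemma applied to second difference quotients,
\[\nabla h_\eps(\theta)=\int T^{-1}\nabla h(T\theta)\,d\pi_\eps,\qquad Q_\eps(\theta):=D^2h_\eps(\theta)|_{\theta^\perp}\ge\int T^{-1}Q(T\theta)T\,d\pi_\eps>0 .\]
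So $K_\eps$ is regular. At its boundary point $x=\nabla h_\eps(\theta)$ we have $H=\tr Q_\eps(\theta)^{-1}$ and $x\cdot\nu=h_\eps(\theta)$. The function $Q\mapsto\tr Q^{-1}$ is convex and decreasing, while $f$ is concave and locally Lipschitz. Hence, by \eqref{aesub} and Jensen's inequality,
\[H_\mu(x)\le\int f(\nabla h(T\theta))\,d\pi_\eps\le f\Big(\int\nabla h(T\theta)\,d\pi_\eps\Big)\le f(x)+C\eps .\]
We take $\delta_\eps=C\eps$.

\step3 Fix $x_1\in\inte K$. The derivative at $s=1$ of $s\mapsto J(x_1+s(K-x_1))$ is
\[D(K,f)=\int_{\partial K}\big(n-1-a\,x\cdot(x-x_1)\big)d\sigma-\int_K\dive_\mu\big(f(x)(x-x_1)\big)d\mu ,\]
and it vanishes by \eqref{almost}. The area measures of $\partial K_\eps$ converge weakly to that of $\partial K$, and $\chi_{K_\eps}\to\chi_K$ in $L^1$. Thus $D(K_\eps,f+\delta_\eps)\to0$. By \eqref{tang},
\[D(K_\eps,f+\delta_\eps)=-\int_{\partial K_\eps}(f+\delta_\eps-H_\mu)\,(x-x_1)\cdot\nu\,d\sigma .\]
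Since $(x-x_1)\cdot\nu$ is bounded below on $\partial K_\eps$ by a positive constant independent of small $\eps$, we get $e(K_\eps,f+\delta_\eps)\to0$.
\end{proof}

In the next statement, $\mu_E=\chi_E\mu/\mu(E)$ and $W_2$ is the quadratic Wasserstein distance. The last term of \eqref{logiso} is understood to be zero when $\kappa=0$.

\begin{thm}\label{thex}
Assume (H1) and (H2), and let $\mu(B_{r_*})<v<\mu(\{g<+\infty\})$. There are a convex body $K$ with $\mu(K)=v$ and $\cF(K)<+\infty$, and a number $b\in\R$, such that every set $E$ with $0<\mu(E)<+\infty$ satisfies
\begin{equation}\label{logiso}
\frac{\cF(E)}{\mu(E)}\ge\frac{\cF(K)}v-b\log\frac{\mu(E)}v+\frac\kappa4W_2^2(\mu_E,\mu_K).
\end{equation}
In particular $K$ solves \eqref{prob}. Moreover, all solutions of \eqref{prob} are bounded.
\end{thm}

\begin{proof}
\step1 We construct approximate critical points. By inf-convolution of $g-\frac\kappa2|x|^2$ with large multiples of $|x|$, we find finite functions $g_j\uparrow g$ such that $g_j-\frac\kappa2|x|^2$ is convex and $g_1-a|x|\to+\infty$ at infinity. Adding a constant to $g$, we may assume that $g_1\ge0$. Let $\cF_j\le\cF$ be the energy with potential $g_j$.

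Choose convex bodies $L_0\subset L$ in the interior of $\{g<+\infty\}$ with $\mu(L_0)=v<\mu(L)$. Both have finite energy. We minimize
\[\mathcal G_j(K')=\cF_j(K')+\frac j2\big(\mu(K')-v\big)^2\]
among convex bodies $K'$. The infimum is at most $\cF(L_0)$, so for large $j$ the measures along a minimizing sequence stay away from zero.

Removing a subset of measure $\delta$ increases the penalty by at most $jv\delta$. By Lemma \ref{lemcut}, we may thus restrict ourselves to the bodies contained in a large ball, depending on $j$. Blaschke's theorem then gives a minimizer $K^j$. It satisfies $\cF_j(K^j)\le\cF(L_0)$, and $\mu(K^j)\to v$.

Expanding the square, we see that $K^j$ satisfies \eqref{almost} with $\Lambda=j/2$ and $f=j(v-\mu(K^j))-g_j$. We apply Lemma \ref{lemreg} with $\eps$ small enough, depending on $j$. We obtain regular bodies $K_j$ and numbers $\lambda_j$ such that, with $f_j=\lambda_j-g_j$,
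\[
H_\mu\le f_j\text{ on }\partial K_j,\qquad\mu(K_j)\to v,\qquad\cF_j(K_j)\le C,\qquad\big(1+\max_{K_j}|x|\big)\,e(K_j,f_j)\to0 .
\]
For large $j$ the pair $(K_j,f_j)$ satisfies \eqref{sub}. We give the index $j$ to the corresponding objects of Sections \ref{secfield} and \ref{sectr}.

\step2 Let $E$ be bounded with $\mu(E)>0$ and $\cF(E)<+\infty$. Put $m_j=\mu(E)/\mu(K_j)$ and
\[b_j=J_j(K_j)=\cF_j(K_j)-\lambda_j\mu(K_j).\]
Since $J_j(E)/m_j-J_j(K_j)=\cF_j(E)/m_j-\cF_j(K_j)$, Proposition \ref{proptr} gives
\begin{equation}\label{ineqj}
\frac{\cF(E)}{m_j}-\cF_j(K_j)+b_j\log m_j+o(1)\ge\frac{\cR_j}{m_j}+\int_{K_j}\Big(\frac{\Theta(M_j^{-1})}{R_j}+\frac\kappa4|Y_j|^2\Big)d\mu\ge0 .
\end{equation}
For $E=L$, the numbers $\log m_j$ have a positive limit. Hence $b_j$ is bounded below, and $\lambda_j$ is bounded above.

At a point $x$ of $K_j$ farthest from the origin we have $H_\mu\ge-a|x|$, and so $g_1(x)-a|x|\le\lambda_j$. Consequently $\lambda_j$ is also bounded below, and all the $K_j$ lie in a fixed ball $B_{r_0}$.

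Along a subsequence, $K_j$ converges to a convex body $K$ with $\mu(K)=v$, and $b_j/v$ converges to a number $b$. As $g_j\uparrow g$,
\begin{equation}\label{lsc}
\cF(K)\le\liminf_{j\to\infty}\cF_j(K_j).
\end{equation}
Moreover $\int_{K_j}|Y_j|^2d\mu\ge\mu(K_j)W_2^2(\mu_E,\mu_{K_j})$. Passing to the limit in \eqref{ineqj}, we obtain \eqref{logiso} for bounded sets.

\step3 For a general set $E$ of finite energy, we apply \eqref{logiso} to $E\cap B_r$ and let $r\to\infty$. Lemma \ref{lemcut} and the lower semicontinuity of $W_2$ give \eqref{logiso} for $E$.

Finally, let $E$ solve \eqref{prob}. By \eqref{logiso}, $\cF(E\cap B_r)\ge\cF(K)-C\mu(E\setminus B_r)$ for large $r$. Since $\cF(E)=\cF(K)$, Lemma \ref{lemcut} yields
\[\int_{E\setminus B_r}(g-a|x|-C)\,d\mu\le0\]
for a.e.~large $r$. This forces $E$ to be bounded.
\end{proof}

\begin{rem}
Let $\mathcal I(v)$ be the value of \eqref{prob}. Inequality \eqref{logiso} shows that $\mathcal I(v)/v$ is a convex function of $\log v$ on the range of volumes of Theorem \ref{thex}.
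\end{rem}

\section{The Gaussian case}\label{secG}

\begin{proof}[Proof of Theorem \ref{thG}]
Let $K$ be given by Theorem \ref{thex}. If $\gamma(E)=v$, then \eqref{logiso} reads
\[\cF(E)-\cF(K)\ge\frac{\kappa v}4\,W_2^2(\gamma_E,\gamma_K).\]
Since $\kappa>0$, the convex body $K$ is the only solution.

We turn to the last assertion. Take $g=\frac\kappa2|x|^2$ and $0<v<\gamma(B_{1/\kappa})$. If \eqref{prob} had a unique solution and this solution were convex, it would be invariant under rotations. It would thus be a centered ball, of radius smaller than $1/\kappa$.

For small $s$, let $D_s$ be the ball of center $se_1$ and measure $v$, and let $r(s)$ be its radius. The function $r$ is smooth and even. On $\partial D_s$ we have $x=se_1+r\nu$, so that
\[H_\gamma+g=c(s)+(\kappa r-1)\,s\,\nu_1\]
with $c(s)$ independent of the point. The normal velocity of $\partial D_s$ is $\nu_1+r'$, and its integral with respect to $\sigma$ vanishes. Hence
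\[\frac d{ds}\cF(D_s)=(\kappa r-1)\,s\int_{\partial D_s}\nu_1(\nu_1+r')\,d\sigma .\]
As $r'(0)=0$ and $\kappa r(0)<1$, this is negative for small $s>0$. So $D_0$ is not a minimizer, a contradiction.
\end{proof}

\begin{rem}\label{remcomp}
Let us compare the two thresholds for $g=\frac\kappa2|x|^2$. By the proof of Theorem \ref{thCGN} in \cite{CGN}, the set $\{u<\lambda\}$ minimizes $\cF-\lambda\gamma$. It is empty for $\lambda<\bar\lambda$, and by symmetry it is a centered ball for $\lambda>\bar\lambda$. Write $\bar v=\gamma(B_{\bar r})$, and recall that
\[\frac nr\,e^{-r^2/2}\le\frac{P_\gamma(B_r)}{\gamma(B_r)}\le\frac nr .\]
Comparing the empty set with $B_s$ for $s=(n/\kappa)^{1/3}$, we find
\[\bar\lambda\le\frac ns+\frac\kappa2s^2=\frac32n^{2/3}\kappa^{1/3}.\]
Comparing $\{u<\lambda\}$ with the empty set and letting $\lambda\downarrow\bar\lambda$, we find $\frac n{\bar r}e^{-\bar r^2/2}\le\bar\lambda$. Therefore $\bar r\,e^{\bar r^2/2}\ge\frac23(n/\kappa)^{1/3}$. For large $\kappa$ this gives $\bar v\ge c_n\kappa^{-n/3}$, whereas $\gamma(B_{2/\kappa})\le C_n\kappa^{-n}$.
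\end{rem}

\section{The Euclidean case}\label{secE}

Here $a=0$ and we take $\kappa=0$. Uniqueness can no longer be read from \eqref{logiso}, and we use the other two remainders in \eqref{ineqj}.

\begin{proof}[Proof of Theorem \ref{thE}]
Theorem \ref{thex} provides a convex solution $K$. Let $E$ be any solution. It is bounded, so we may use the notation of the proof of that theorem, with $\ell>\sup_E|y|$. We have $m_j\to1$ and $\cF(E)=\cF(K)$. By \eqref{ineqj} and \eqref{lsc},
\begin{equation}\label{zero}
\cR_j\to0,\qquad\int_{K_j}\frac{\Theta(M_j^{-1})}{R_j}\,dx\to0 .
\end{equation}
Recall that $K_j\subset B_{r_0}$, which implies $0\le t_j\le r_0$.

\step1 We show that $E$ is convex. The graph of $t_j$ is part of the boundary of a convex body contained in $\overline B_{r_0}\times[0,r_0]$, so its area is bounded. Hence
\begin{equation}\label{tight}
\int_{\R^n}|\xi|\,d\tau_j=\int_{K_j}|\nabla\phi_j|\,dx\le C .
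\end{equation}
Let $D$ be a ball with $|E\cap D|>0$. The set $\{\nabla\psi_j\in D\}$ has $\tau_j$-measure $|E\cap D|/m_j$. By \eqref{tight}, it contains a point $\xi_j$ which stays bounded as $j\to\infty$. At the point $y_j=\nabla\psi_j(\xi_j)\in D$,
\[\psi_j^*(y_j)=\xi_j\cdot y_j-\psi_j(\xi_j)\le2\ell|\xi_j|\le C(D).\]

Now let $y\in U$. We can find $\delta>0$ and finitely many such balls, with the property that the convex hull of any choice of one point in each ball contains $B_{2\delta}(y)$. The convex functions $\psi_j^*$ are thus uniformly bounded above on $B_{2\delta}(y)$. They are nonnegative because $\psi_j(0)=0$. So they are uniformly Lipschitz on $B_\delta(y)$.

Since $\cR_j\to0$, the perimeter of $E$ in $B_\delta(y)$ vanishes. It follows that $\chi_E$ is a.e.~constant on the connected set $U$. As $E\subset U$ up to a null set, we conclude that $E=U$.

\step2 We show that $E$ is a translate of $K$. Let $\phi_j^*(\xi)=\max_{x\in K_j}(\xi\cdot x-\phi_j(x))$. This function is of class $C^{1,1}$ and $r_0$-Lipschitz, and
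\[h_{K_j}\le\phi_j^*\le h_{K_j}+r_0,\qquad D^2\phi_j^*=\Phi_j^{-1}\le r_0I .\]
Here and below, we regard functions of $x\in K_j$ as functions of $\xi=\nabla\phi_j(x)$.

By Proposition \ref{propz}, $R_j$ is bounded below by a positive constant, and
\[\tr Z_j=p_j+f_j\le\frac1{R_j}+\lambda_j\le C .\]
The density of $\tau_j$ is $\det D^2F(\xi)/\det Z_j$, so it is at least $c\det D^2F(\xi)$. We also have $R_j\le r_0F(\xi)$. Thus \eqref{zero} implies that $\Theta(M_j^{-1})\to0$ in $L^1_{\rm loc}(d\xi)$. Along a subsequence, $M_j\to I$ a.e.

Since $M_j\ge0$, we have a.e.
\[D^2\psi_j-D^2\phi_j^*=\Phi_j^{-1/2}(M_j-I)\Phi_j^{-1/2}\ge-r_0\min\{1,|M_j-I|\}\,I .\]
The singular part of the distributional Hessian of $\psi_j$ is nonnegative, so the inequality between the two extreme terms also holds in the sense of distributions. Its right-hand side tends to zero in $L^1_{\rm loc}$.

Along a further subsequence, $\psi_j$ and $\phi_j^*$ converge locally uniformly to functions $\psi_\infty\le h_U$ and $\phi_\infty^*\ge h_K$, and $\psi_\infty-\phi_\infty^*$ is convex. It therefore lies above an affine function, and for some $x_0\in\R^n$,
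\[h_U(\xi)\ge h_K(\xi)+x_0\cdot\xi-C\qquad\text{for all }\xi\in\R^n.\]
By homogeneity, $K+x_0\subset\overline U$. These two convex bodies have the same volume, so they coincide.
\end{proof}

\begin{rem}
If $g$ is strictly convex, then so is $x_0\mapsto\int_{K+x_0}g\,dx$ on its domain, and the solution is unique.
\end{rem}

Taking $g=0$ on a convex body and $g=+\infty$ outside, we obtain the answer to the problem considered in \cite{SZ}.

\begin{cor}
Let $C\subset\R^n$ be a convex body and let $0<v<|C|$. The sets of least perimeter among the subsets of $C$ of volume $v$ are convex, and they are unique up to translation.
\end{cor}

\end{document}
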